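# CAT(0) groups are semistable at infinity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every group acting properly and cocompactly on a proper CAT(0) space is semistable at infinity. In the one-ended case semistability holds with a linear bound. It follows that $H^2(G;\mathbb ZG)$ is free abelian for every CAT(0) group $G$, and that every boundary of a one-ended CAT(0) group has the shape of a locally connected continuum.

## 1. Introduction

A *CAT(0) group* is a group $G$ acting properly and cocompactly by isometries on a proper CAT(0) space $X$. Suppose $X$ has one end. Then $X$ and $G$ are called *semistable at infinity* if any two proper rays in $X$ are properly homotopic. Equivalently, the fundamental groups of the complements of an exhausting sequence of balls, based along a ray, satisfy the Mittag-Leffler condition [Ge, §16.1]. A group with several ends is semistable if it is semistable at each end.

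The CAT(0) Semistability Conjecture asserts that every one-ended CAT(0) group is semistable at infinity [Gb]. It is the main question of Geoghegan and Swenson's paper [GS], and it is listed as open in Mihalik's manual [M3]. Semistability was known for:

- hyperbolic groups [BM, Le, Bo, Swa], with a linear bound [FGO];
- Coxeter and Artin groups [M2];
- CAT(0) groups with isolated flats and, more generally, groups hyperbolic relative to finitely presented semistable subgroups [HR, MS, HM];
- one-ended CAT(0) groups that are not of rank one [GS];
- groups acting properly and cocompactly on CAT(0) cube complexes (Shepherd [Sh]).

For general one-ended CAT(0) groups, Papasoglu and Swenson [PS] proved that $\partial X$ has no cut point. Geoghegan and Swenson proved that the boundary of a counterexample must have a weak cut point separating two open sets.

We prove the conjecture.

**Theorem A.** *Every CAT(0) group is semistable at infinity.*

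We deduce this from a quantitative statement. Write $B(p,r)$ for the closed ball.

**Theorem B.** *Let $G$ act properly and cocompactly by isometries on a one-ended proper CAT(0) space $X$. There is $\lambda>1$ with the following property. Let $\omega$ be a geodesic ray starting at a point $p\in X$, let $r\ge1$, and let $t>R\ge\lambda r$. Then*
$$\pi_1\big(X\setminus B(p,R),\omega(t)\big)\quad\text{and}\quad \pi_1\big(X\setminus B(p,\lambda r),\omega(t)\big)$$
*have the same image in $\pi_1\big(X\setminus B(p,r),\omega(t)\big)$.*

**Corollary C.** *Let $G$ act properly and cocompactly by isometries on a proper CAT(0) space $X$.*

1. *$H^2(G;\mathbb ZG)$ is free abelian.*
2. *If $G$ is one-ended, then $\partial X$ is pointed $1$-movable and is shape equivalent to a locally connected continuum.*
3. *If $G$ is one-ended and simply connected at infinity, then for $r\ge 1$ every loop in the unbounded component of $X\setminus B(p,\lambda r)$ is null-homotopic in $X\setminus B(p,r)$.*

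**Outline.** Suppose Theorem B fails. In §3 we use covering spaces of complements of balls to obtain a two-colouring of $\partial X\setminus\{c\}$, for some point $c$. We call it a *cut*. This refines the limiting argument of [BM] and [GS]. Keeping the covering spaces lets us slide a cut along the axis of an isometry (Lemma 3.4).

The translates of a cut may cross, so they need not define a tree. In §4 we refine all cuts at $c$ to a canonical partition, defined using both the cone topology and the Tits metric. One part of this partition has finite stabilizer, and its translates are nested on the orbit of $c$. Sliding and this partition are the main new ingredients.

In §5 we obtain a non-nesting action on an $\mathbb R$-tree. In §6 we rule it out with Levitt's theorem, the Rips machine and accessibility. This last step follows the strategy used for cut points by Bowditch, Swarup and Swenson [Bo, Swa, Swe].

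## 2. Preliminaries

Until the end of the proof of Theorem B, $G$ and $X$ are as in that theorem, and $o\in X$ is a base point. Topological terms refer to the cone topology on $\overline X=X\cup\partial X$. A *continuum* is a compact connected set. We use the following standard facts [BH, II.6, II.8, II.9, III.Γ.1].

- $\overline X$ is compact and metrizable, and $\partial X$ is a continuum with more than one point. If $p_n\in X$ converge to $c\in\partial X$, then $d(\cdot,p_n)-d(o,p_n)$ converges to the Busemann function $b_c$ vanishing at $o$.
- The angular metric and the Tits metric are related by $\angle=\min(d_T,\pi)$, and $\angle$ is lower semicontinuous. Points at finite Tits distance are joined by a Tits geodesic, which is also a path in the cone topology.
- If $x_n,y_n\in X$ converge to $\xi,\eta\in\partial X$, then the comparison angles satisfy $\liminf\overline\angle_o(x_n,y_n)\ge\angle(\xi,\eta)$.
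- If $\angle(\xi,c)>\pi/2$, then $b_c\to+\infty$ along the ray $[o,\xi)$.
- $G$ is finitely presented, and its finite subgroups have bounded order. An element $h$ of infinite order has an axis. We write $h^+$ and $h^-$ for its attracting and repelling endpoints.

The *Tits component* of $\xi$ is the path connected set
$$\Theta(\xi)=\{\eta\in\partial X: d_T(\xi,\eta)<\infty\}.$$

By Ontaneda's theorem [On], there is $\mu\geq 0$ such that for all $p,x\in X$ some geodesic ray from $p$ meets $B(x,\mu)$.

We also use *boundary bumping*: if $U$ is a proper open subset of a continuum and $z\in U$, then the component of $z$ in $\overline U$ meets $\overline U\setminus U$.

The three results below are known, and we include short proofs. The first is the $\pi$-convergence property of [PS].

**Lemma 2.1.** *Let $g_n\in G$ and $x_n\in\overline X$. Suppose that $g_no\to\alpha$, $g_n^{-1}o\to\beta$, $x_n\to\xi$ and $g_nx_n\to\eta$, with all four limits in $\partial X$. Then*
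$$\angle(\xi,\beta)+\angle(\eta,\alpha)\le\pi .$$
*In particular, if $h\in G$ has infinite order, then as $n\to+\infty$:*

*(a) for $\xi\in\partial X\setminus\{h^-\}$, every accumulation point of $h^n\xi$ lies in $\Theta(h^+)$;*

*(b) $h^n\to h^+$ uniformly on each compact subset of $\partial X\setminus\Theta(h^-)$.*

*Proof.* By approximation we may assume $x_n\in X$. The comparison triangle for $o,g_n^{-1}o,x_n$ gives
$$\overline\angle_o(g_n^{-1}o,x_n)+\overline\angle_o(g_no,g_nx_n)\le\pi.$$
Take lower limits. ∎

The second is essentially due to Ruane [Ru] and Swenson [Swe]. Write $\operatorname{Fix}(h)$ for the fixed set of $h$ in $\partial X$.

**Lemma 2.2.** *Let $c\in\partial X$, and let $h\in G$ have infinite order.*

*(a) If a finite set $S\subset G$ fixes $c$, then it fixes a second point of $\partial X$.*

*(b) If $hc=c$, then $\angle(c,h^-)+\angle(c,h^+)=\pi$ and $\operatorname{Fix}(h)\setminus\{c\}$ is path connected.*

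*(c) If $\Theta(h^-)=\Theta(h^+)$ and $c\ne h^\pm$, then some path in $\partial X\setminus\{c\}$ joins $h^-$ to $h^+$.*

*Proof.* (a) Choose $L$ so that the closed convex set
$$W=\{x: d(x,sx)\le L\text{ for all }s\in S\}$$
is nonempty. It contains a ray to $c$, because a bounded convex function on a ray is nonincreasing.

Let $K$ be compact with $GK=X$. As $g$ ranges over the elements with $gK\cap W\neq\emptyset$, the tuple $(g^{-1}sg)_{s\in S}$ takes finitely many values. Hence the centralizer of $S$ acts cocompactly on $W$. An unbounded proper cocompact CAT(0) space contains a line. Both endpoints of a line in $W$ are fixed by $S$.

(b) Take $S=\{h\}$ and let $L$ be the translation length. Then $W=\operatorname{Min}(h)=W_0\times\mathbb R$, and $\operatorname{Fix}(h)=\partial W$ is the spherical suspension of $\partial W_0$ with poles $h^\pm$. The centralizer preserves the splitting and acts cocompactly on $W_0$. So $\partial W_0$ is empty or has at least two points. Both assertions follow.

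(c) Let $\sigma$ be a Tits geodesic from $h^-$ to $h^+$. If $\sigma$ or $h\sigma$ misses $c$, we are done. Otherwise $c$ and $h^{-1}c$ lie on $\sigma$ at the same distance from $h^-$. Then $hc=c$, and (b) applies. ∎

The third is a recent theorem of Hou, Izeki, Ji, Karlsson and Wu [HIJKW]. The proof below uses their idea of swapping two blocks of a random walk.

**Theorem 2.3.** *Every infinite subgroup of $G$ contains an element of infinite order.*

*Proof.* Suppose not. Since finite subgroups have bounded order, $G$ contains an infinite finitely generated subgroup $H$ of some finite exponent $N$. Amenable subgroups of $G$ are virtually abelian [AB], so $H$ is not amenable.

Put $|g|=d(o,go)$, and let $w_n$ be simple random walk on $H$. By Kingman's theorem, $|w_n|/n$ converges almost surely to a constant $\ell$. By Kesten's theorem, $\sup_g\mathbb P(w_n=g)$ decays exponentially. Since $\#\{g:|g|\le t\}$ grows at most exponentially, $\ell>0$.

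If $a,b$ are independent copies of $w_n$, then both $ab$ and $ba$ are distributed as $w_{2n}$. So there are $a_n,b_n\in H$ with
$$|a_n|/n\to\ell,\quad |b_n|/n\to\ell,\quad |a_nb_n|/n\to2\ell,\quad |b_na_n|/n\to2\ell .$$
Consider the closed $2N$-gon with vertices $o,\ a_no,\ a_nb_no,\ \dots,\ (a_nb_n)^No=o$. Rescale by $1/n$ and take an ultralimit. We obtain a nonconstant closed local geodesic in a CAT(0) space, which is impossible. ∎

## 3. Cuts

A *colouring* consists of a point $p\in X$, radii $0<r\le R$, a covering map
$$Y\to X\setminus B(p,r),\qquad y\mapsto\bar y,$$
and a locally constant function $F$ from the preimage of $X\setminus B(p,R)$ to $\{0,1\}$.

Let $y\in Y$ and $\xi\in\partial X$, and suppose the ray $[\bar y,\xi)$ misses $B(p,r)$. Lift this ray starting at $y$. Then $F$ is eventually constant along the lift, and we denote its eventual value by $F(y,\xi)$.

**(3.1)** *The function $F(\cdot,\cdot)$ is defined on an open subset of $Y\times\partial X$ and is locally constant there.*

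Indeed, take $t>d(\bar y,p)+R+2$. A nearby ray stays outside $B(p,R)$ after time $t$. On $[0,t]$, the geodesic homotopy between the two rays misses $B(p,r)$, and its track at time $t$ misses $B(p,R)$. Lifting this homotopy proves (3.1).

Consider colourings $(p_n,r_n,R_n,Y_n,F_n)$ with points $y_n\in Y_n$ over $o$. We say that they *converge to* $c\in\partial X$ if
$$p_n\to c,\qquad \frac{r_n}{d(o,p_n)}\to0,\qquad \sup_n\big(R_n-d(o,p_n)\big)<\infty. \tag{3.2}$$
In this case we write $f_n=F_n(y_n,\cdot)$.

**Lemma 3.1.** *Assume (3.2).*

*(a) Let $B\subset X$ be a ball, and let $K\subset\partial X\setminus\{c\}$ be compact. For large $n$, every ray from a point of $B$ to a point of $K$ misses $B(p_n,r_n)$.*

*(b) If $\angle(\xi,c)>\pi/2$, then $\xi$ has a neighbourhood on which $f_n$ is defined and constant for all large $n$.*

*Proof.* (a) By (3.2) and comparison, any sequence $p_n'\in B(p_n,r_n)$ converges to $c$. If infinitely many $p_n'$ lay on rays from $B$ to $K$, a subsequence would converge to a point of $K$.

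(b) Choose $C\ge0$ with $R_n\le d(o,p_n)+C$. For $\eta\in\partial X$, let $\eta(\cdot)$ denote the ray from $o$ to $\eta$. Choose $t$ with $b_c(\xi(t))>C+1$. For large $n$, every $x\in B(\xi(t),1)$ satisfies
$$d(x,p_n)>d(o,p_n)+C,$$
and $B(o,t+1)$ misses $B(p_n,r_n)$.

Suppose $d(\eta(t),\xi(t))<1$. The convex function $s\mapsto d(\eta(s),p_n)$ is larger at $t$ than at $0$, so $\eta[t,\infty)$ misses $B(p_n,R_n)$. Lift the simply connected set $B(o,t+1)$ through $y_n$. Then $f_n(\eta)$ is the value of $F_n$ on the lifted ball $B(\xi(t),1)$, which does not depend on $\eta$. ∎

By (a), for each $\xi\ne c$ the value $f_n(\xi)$ is defined for large $n$.

**Definition.** A *cut at $c$* is a function $f:\partial X\setminus\{c\}\to\{0,1\}$ that is a pointwise cluster point of $(f_n)$, for some sequence of colourings converging to $c$. That is, on each finite set, $f$ agrees with $f_n$ for infinitely many $n$.

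By Tychonoff's theorem, every convergent sequence of colourings yields a cut. The notion does not depend on $o$. Indeed, moving $y_n$ along the lift of a segment $[o,o']$ preserves (3.2), and it does not change $f_n(\xi)$ for large $n$, by (3.1) and Lemma 3.1(a).

By (3.1) and Lemma 3.1, a cut $f$ at $c$ has the following properties.

**(C1)** $f$ is constant on every continuum in $\partial X\setminus\{c\}$.

**(C2)** $f$ is constant on a neighbourhood of each point $\xi$ with $\angle(\xi,c)>\pi/2$.

**Proposition 3.2.** *If Theorem B fails, then there are points $a,b,c\in\partial X$ and a cut $f$ at $c$ such that*
$$\angle(a,c)=\angle(b,c)=\pi,\qquad f(a)\ne f(b).$$

*Proof.* Let $n\geq\mu+2$, and choose $p,\omega,r,R,t$ violating the theorem for $\lambda=n$. Let $Y$ be the disjoint union of the universal covers of the components of $X\setminus B(p,r)$. For $s\geq r$, let $Y_s\subset Y$ be the preimage of $X\setminus B(p,s)$. By a *lifted ray* we mean a lift of $\rho|_{(r,\infty)}$, where $\rho$ is a geodesic ray from $p$.

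Some loop at $\omega(t)$ in $X\setminus B(p,nr)$ represents an element outside the image of $\pi_1(X\setminus B(p,R),\omega(t))$. The endpoints of a lift of this loop lie on lifts $\omega_0,\omega_1$ of $\omega$. The tails of $\omega_0$ and $\omega_1$ lie in the same component of $Y_{nr}$. They lie in different components of $Y_R$, because the components of $Y$ are simply connected.

Choose $s\ge nr$ such that the tails lie in the same component of $Y_s$ and in different components of $Y_{s+1}$. Let $F$ be the indicator function of the component of $Y_{s+1}$ containing the tail of $\omega_1$. Then $(p,r,s+1,Y,F)$ is a colouring. Give each lifted ray the eventual value of $F$ along it as its colour.

For $y\in Y_s$ and $u\le\mu+1$, the ball $B(\bar y,u)$ misses $B(p,r)$. Let $\widetilde B(y,u)$ be its lift through $y$. By Ontaneda's theorem, each $\widetilde B(y,\mu)$ meets a lifted ray. Moving in small steps along a path in $Y_s$ from $\omega_0$ to $\omega_1$, we find $y\in Y_s$ such that $\widetilde B(y,\mu+1)$ meets lifted rays of both colours.

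Fix $D$ with $G\cdot B(o,D)=X$, and translate everything so that $d(o,\bar y)\le D$. Now restore the index $n$. We have
$$R_n=s_n+1,\qquad d(o,p_n)\ge s_n-D\ge nr_n-D.$$
Put $B=B(o,D+\mu+1)$. For large $n$, this ball has a lift $\widetilde B_n$ that meets lifted rays of both colours. Let $y_n\in\widetilde B_n$ lie over $o$. After passing to a subsequence, the colourings converge to a point $c$.

Let $a_n,b_n\in\partial X$ be the endpoints of the projections of the two rays, of colours $0$ and $1$ respectively. These projections start at $p_n$ and meet $B$. After a further subsequence they converge to lines from $c$ to $a=\lim a_n$ and from $c$ to $b=\lim b_n$. Thus $\angle(a,c)=\angle(b,c)=\pi$.

By Lemma 3.1 and (3.1), $a$ has a compact neighbourhood $K$ such that $F_n(\cdot,\cdot)$ is defined and constant on $\widetilde B_n\times K$ for large $n$. Since eventually $a_n\in K$, this constant is $0$. So $f_n(a)=0$ for large $n$, and likewise $f_n(b)=1$. Any cluster point $f$ is the required cut. ∎

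**Proposition 3.3.** *For $f$ and $c$ as in Proposition 3.2, the orbit $Gc$ is dense in $\partial X$. Consequently $f$ takes each value at infinitely many points of $Gc$, and $G$ is not virtually abelian.*

*Proof.* Suppose $M\subsetneq\partial X$ is closed and $G$-invariant and has at least two points. The lower semicontinuous function
$$\zeta\mapsto\sup_{m\in M}\angle(\zeta,m)$$
attains a minimum $\rho>0$. Call its minimizers *centres* of $M$. We claim that $\rho<\pi$ and that $c$ is the only centre.

Given $\eta\in\partial X$, choose $g_n\in G$ such that $g_no\to\eta$ and $g_n^{-1}o$ converges to some $\eta'$. For $m\in M$, any accumulation point $m'\in M$ of $g_nm$ satisfies $\angle(\eta,m')\le\pi-\angle(\eta',m)$, by Lemma 2.1. Therefore
$$\min_{m'\in M}\angle(\eta,m')\le\pi-\rho .$$
Taking $\eta\notin M$ gives $\rho<\pi$. It follows that $d_T(\eta,\zeta)\le\pi$ for every $\eta$ and every centre $\zeta$.

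By (C1), the union of Tits geodesics from $a$ to $\zeta$ and from $b$ to $\zeta$ contains $c$. These geodesics have length at most $\pi$, while $d_T(a,c)$ and $d_T(b,c)$ are at least $\pi$. So $\zeta=c$, proving the claim. In particular, if such an $M$ exists, then $G$ fixes $c$.

But $G$ does not fix $c$. If it did, it would fix a second point $m$ by Lemma 2.2(a). The claim for $M=\{c,m\}$ would give $\rho=\angle(c,m)<\pi$. The Tits midpoint of $c$ and $m$ would then contradict the minimality of $\rho$.

Hence $\overline{Gc}$ has at least two points and must equal $\partial X$. By (C2), $f$ is constant near $a$ and near $b$. Since $\partial X$ has no isolated points, $f$ takes each value infinitely often on $Gc$. Finally, the elements of an abelian subgroup of finite index would have bounded displacement. They would act trivially on $\partial X$, making $Gc$ finite. ∎

The next lemma applies to arbitrary cuts. We will use it to control stabilizers.

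**Lemma 3.4 (Sliding).** *Let $f$ be a cut at $c$, let $h\in G$ have infinite order, and let $z\in\partial X\setminus\{c\}$. Suppose that $f(\xi)\ne f(z)$ for each $\xi\in\{h^-,h^+\}\setminus\{c\}$. After possibly replacing $h$ by $h^{-1}$, we have $h^+\ne c$, and there is a cut $f'$ at a point $c'$ such that:*

*(i) either $c'=h^{-k}c$ for some $k\ge0$, or $\angle(c',h^-)\le\pi-\angle(c,h^+)$;*

*(ii) either $c'\in\{z,hz\}$, or $f'(z)\ne f'(hz)$.*

*Proof.* The hypothesis implies $z\ne h^\pm$. Take the base point $o=\gamma(0)$ on an axis $\gamma$ of $h$. Choose colourings defining $f$, and pass to a subsequence on which $f_n=f$ on $\{z,h^-,h^+\}\setminus\{c\}$.

The function $t\mapsto d(\gamma(t),p_n)$ is convex. After passing to a subsequence and possibly inverting $h$ and reversing $\gamma$, we may therefore assume
$$d(\gamma(t),p_n)\ge d(o,p_n)>r_n\qquad\text{for all }t\ge0\text{ and all }n. \tag{3.3}$$
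In the limit $b_c(\gamma(t))\ge0$ for $t\ge0$, so $h^+\ne c$.

Fix $n$. Lift $\gamma[0,\infty)$ starting at $y_n$, and let $y_{n,k}$ be the point of the lift over $h^ko$. Call $k\ge0$ *good* if both of the following hold:

- every ray from a point of $[h^ko,h^{k+1}o]$ to $h^kz$ or to $h^{k+1}z$ misses $B(p_n,r_n)$;
- $F_n(y_{n,k},h^kz)=F_n(y_{n,k},h^{k+1}z)$.

If every $k$ were good, then (3.1) would give $F_n(y_{n,k},h^kz)=f_n(z)$ for all $k$. However, for large $k$ the ray $h^k[o,z)$ misses $B(p_n,R_n)$, because $h^{-k}B(p_n,R_n)$ converges to $h^-\ne z$. For large $k$ we therefore have
$$F_n(y_{n,k},h^kz)=F_n(y_{n,k})=f_n(h^+)\ne f_n(z).$$
So some $k_n\ge0$ is not good.

Translate the $n$-th colouring by $h^{-k_n}$, and use $y_{n,k_n}$ as its point over $o$. The new centre $p_n'=h^{-k_n}p_n$ satisfies $d(o,p_n')\ge d(o,p_n)$ by (3.3). So a subsequence of the new colourings converges, in the sense of (3.2), to some point $c'$. We may assume that $k_n$ is constant or tends to infinity. This gives (i), using Lemma 2.1 in the second case.

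Let $f'$ be a cut defined by this subsequence. If $c'\notin\{z,hz\}$, then Lemma 3.1(a) shows that $k_n$ satisfies the first condition for being good when $n$ is large. It must therefore fail the second. Thus $f_n'(z)\ne f_n'(hz)$ for all large $n$, which gives (ii). ∎

## 4. A canonical partition

Let $\Theta$ be a Tits component. A *$\Theta$-link* is a subset of $\partial X$ of one of the following types:

**(L1)** a continuum;

**(L2)** a connected component of $\partial X\setminus\Theta$;

**(L3)** a set $Q\cup\{h^+\}$, where $Q$ is a component of $\partial X\setminus\Theta$, and $h\in G$ is an element of infinite order with $hQ=Q$ and $h^-,h^+\in\Theta$.

All links are connected. In type (L3) this holds because $h^+\in\overline Q$, by Lemma 2.1(b).

Let $c\in\Theta$. Call a partition of $\partial X\setminus\{c\}$ *admissible* if every $\Theta$-link missing $c$ lies in a single part, and every part $A$ satisfies
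$$\overline A\subset A\cup\Theta. \tag{4.1}$$
The trivial partition is admissible. So is the common refinement of any family of admissible partitions. There is therefore a finest admissible partition, and we call its parts the *classes of $c$*.

The construction is $G$-equivariant. By (L2), every connected set disjoint from $\Theta(c)$ lies in a single class of $c$.

**Lemma 4.1.** *Every cut $f$ at $c$ is constant on each class of $c$.*

*Proof.* Put $\Theta=\Theta(c)$. We check that the fibres of $f$ form an admissible partition. Property (C1) handles (L1), and (C2) handles (L2) and (4.1).

Let $Q\cup\{h^+\}$ be a link of type (L3) missing $c$, and let $z\in Q$. Suppose $f(h^+)\ne f(z)$. Since $h^+\in\overline Q$, the function $f$ is not constant near $h^+$. By (C2), $\angle(h^+,c)\le\pi/2$, so $h^-\ne c$. Lemma 2.2(c) and (C1) now give $f(h^-)=f(h^+)$.

Apply Lemma 3.4, possibly inverting $h$, to get a cut $f'$ at $c'$. Since $h\Theta=\Theta$, both alternatives in (i) give $c'\in\Theta$. So $c'\notin Q$, and $f'$ is constant on $Q$ by (C2). As $z,hz\in Q$, this contradicts (ii). ∎

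**Lemma 4.2.** *If $D$ is a class of $c$ and $c'\in\partial X\setminus D$, then $D$ lies in a single class of $c'$.*

*Proof.* Put $\Theta=\Theta(c)$ and $\Theta'=\Theta(c')$. Subdivide $D$ by intersecting it with the classes $D'$ of $c'$, and leave the other classes of $c$ unchanged. It suffices to show that the resulting partition is admissible.

If $\Theta'=\Theta$, then a $\Theta$-link contained in $D$ misses $c'$, so it lies in a class of $c'$.

If $\Theta'\ne\Theta$, then the connected set $\Theta'$ lies in the class of $c$ containing $c'$, so it misses $D$. A link contained in $D$ is then a connected set missing $\Theta'$. Again it lies in a class of $c'$.

In both cases $D\cap\Theta'\subset\Theta$, and so
$$\overline{D\cap D'}\subset(D\cup\Theta)\cap(D'\cup\Theta')\subset(D\cap D')\cup\Theta .$$
This is (4.1). ∎

Two distinct points might have a class in common. Such classes are the obstruction to nesting, and the next lemma controls them.

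**Lemma 4.3.** *Suppose $D$ is a class of two distinct points $c$ and $c'$. Then $\Theta(c)=\Theta(c')$, the set $D$ is disjoint from $\Theta(c)$, and the stabilizer of $D$ in $G$ is finite.*

*Proof.* Put $\Theta=\Theta(c)$. By boundary bumping, each point of $D$ lies in continua that miss $c$ but come arbitrarily close to it. So $c\in\overline D\setminus D$. Condition (4.1) at $c'$ gives $c\in\Theta(c')$.

Suppose $x\in D\cap\Theta$. Follow a Tits geodesic from $x$ to $c$ until it first meets $\{c,c'\}$. This gives a continuum containing $x$ and exactly one of the two points. Since $D$ is a class of the other point, the continuum lies in $D$. But neither point lies in $D$. Hence $D\cap\Theta=\emptyset$.

By (L2), $D$ is a union of components of $\partial X\setminus\Theta$. Subdividing $D$ into these components preserves admissibility, because links are connected and components are closed in $\partial X\setminus\Theta$. So $D$ is a single component.

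Suppose the stabilizer of $D$ is infinite. By Theorem 2.3 it contains an element $h$ of infinite order. Since $hc\in\overline D\setminus D\subset\Theta$, we have $h\Theta=\Theta$.

We claim that $h^\pm\notin\Theta$. Suppose, say, that $h^+\in\Theta$. As $\Theta$ has more than one point, there is $\xi$ with $0<\angle(\xi,h^+)<\pi$. Let $\eta$ be an accumulation point of $h^{-n}\xi$ as $n\to+\infty$. Then $\eta\in\Theta(h^-)$ by Lemma 2.1(a), and $\angle(\eta,h^+)<\pi$ by lower semicontinuity. So $h^-\in\Theta$ too. Now $D\cup\{h^+\}$ and $D\cup\{h^-\}$ are links of type (L3), and at least one of them misses $c$. This contradicts $D\cap\Theta=\emptyset$ and proves the claim.

Pick $z\in D$. After possibly inverting $h$, we have $z\ne h^-$. By Lemma 2.1(a), $\overline D$ meets $\Theta(h^+)$. This set is connected and disjoint from $\Theta$, so $\Theta(h^+)\subset D$.

Let $\sigma\subset\Theta$ be a path from $c$ to $hc$. By Lemma 2.1(b), the paths $h^n\sigma$ converge to $h^+$. For large $k$, the set
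$$\{h^+\}\cup\bigcup_{n\ge k}h^n\sigma$$
is therefore a continuum missing $c$. It meets $D$, so it lies in $D$. It also meets $\Theta$, a contradiction. ∎

**From now on assume that Theorem B fails.** Fix $f$ and $c$ as in Proposition 3.2, and put $\Omega=Gc$.

**Proposition 4.4.** *There is a class $A$ of $c$ that meets $\Omega$, has finite stabilizer, and satisfies:*

**(N)** *If $c'\in A$, then no class meeting $\Omega$ is a class of both $c$ and $c'$.*

*Proof.* Suppose first that some class $A$ of $c$ meets $\Omega$ and is also a class of another point. By Lemma 4.3, $A$ has finite stabilizer and misses $\Theta(c)$. Thus any $c'\in A$ has $\Theta(c')\ne\Theta(c)$, and Lemma 4.3 gives (N).

Now suppose there is no such class. Then (N) is automatic. Moreover, an element of $G$ preserving a class of $c$ that meets $\Omega$ must fix $c$.

Let $\Phi$ be the union of the sets $\operatorname{Fix}(h)\setminus\{c\}$, over all $h\in G$ of infinite order fixing $c$. By Lemma 2.2(a) and (b), these sets are path connected and intersect pairwise. So $f$ takes at most one value on $\Phi$. By Proposition 3.3 and Lemma 4.1, there is a class $A$ meeting $\Omega$ on which $f$ takes a value that it does not take on $\Phi$.

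Suppose $A$ has infinite stabilizer. By Theorem 2.3, some $h$ of infinite order preserves $A$, and hence fixes $c$. Pick $z\in A$. Since $\{h^-,h^+\}\setminus\{c\}\subset\Phi$, Lemma 3.4 applies. After possibly inverting $h$, it gives a cut $f'$ at a point $c'$.

We claim that $c'\notin A$. This is clear if $c'=c$. Otherwise, (i) and Lemma 2.2(b) give
$$\angle(c',h^-)\le\pi-\angle(c,h^+)=\angle(c,h^-)<\pi .$$
So the Tits geodesic from $h^-$ to $c'$ misses $c$. Hence $h^-\in\Phi$ and $f(c')=f(h^-)$, which proves the claim.

By Lemmas 4.2 and 4.1, $f'$ is defined and constant on $A$. Since $z,hz\in A$, this contradicts (ii). ∎

## 5. An action on an $\mathbb R$-tree

Fix $A$ as in Proposition 4.4, and put $\mathfrak a=A\cap\Omega$. For $\mathfrak h\subset\Omega$, write $\mathfrak h^*=\Omega\setminus\mathfrak h$. The members of the countable family
$$\mathcal H=\{g\mathfrak a,\ g\mathfrak a^*: g\in G\}$$
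will be called *halfspaces*. The set $\mathfrak a^*$ is infinite, by Proposition 3.3 and Lemma 4.1.

**Lemma 5.1.**

*(a) If $c'\in\mathfrak a$, then $\mathfrak a^*$ lies in the class of $c'$ containing $c$.*

*(b) $\mathcal H$ is nested: for $\mathfrak h,\mathfrak k\in\mathcal H$, one of $\mathfrak h,\mathfrak h^*$ is contained in one of $\mathfrak k,\mathfrak k^*$.*

*(c) Every halfspace has finite stabilizer.*

*(d) Some $g\in G$ satisfies $g\mathfrak a\subsetneq\mathfrak a$. In particular, every halfspace is infinite.*

*Proof.* (a) Let $w\in\mathfrak a^*\setminus\{c\}$, and let $D\ne A$ be the class of $c$ containing $w$. By Lemma 4.2, $D$ lies in a class $D'$ of $c'$. If $c\notin D'$, the same lemma gives $D'\subset D$. Then $D=D'$, contrary to (N). So $c\in D'$.

(b) It suffices to compare $\mathfrak a$ with $g\mathfrak a$. If $gc\notin A$, then by Lemma 4.2 the set $A$ is contained in $gA$ or disjoint from it. The case $c\notin gA$ is symmetric. If $gc\in A$ and $c\in gA$, then $\mathfrak a^*\subset g\mathfrak a$ by (a).

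(c) By Lemma 4.2,
$$gc\notin A\ \text{ and }\ c\notin gA\quad\Longrightarrow\quad gA=A\ \text{ or }\ gA\cap A=\emptyset. \tag{5.1}$$
So $g\mathfrak a=\mathfrak a$ implies $gA=A$.

(d) Suppose there is no such $g$. If $gc\in A$ and $c\notin gA$, then (a) gives $g\mathfrak a\subset\mathfrak a\setminus\{gc\}$, which is excluded. Applying this also to $g^{-1}$, we find that $gc\in A$ if and only if $c\in gA$.

Choose $g_1$ with $g_1c\in A$. Then $\mathfrak a^*\subset g_1\mathfrak a$ by (a). Since $\mathfrak a^*$ is infinite and $A$ has finite stabilizer, we can choose $g_2$ with $g_2c\notin A$ and $g_2A\ne A$. Then $c\notin g_2A$, and (5.1) gives
$$g_2\mathfrak a\subset\mathfrak a^*\setminus\{c\}\subsetneq g_1\mathfrak a .$$
So $g_1^{-1}g_2\mathfrak a\subsetneq\mathfrak a$, a contradiction. ∎

**Lemma 5.2.** *Suppose that $g\mathfrak h\subsetneq\mathfrak h$, where $g\in G$ and $\mathfrak h\in\mathcal H$. Then $g$ has infinite order, and:*

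*(a) $\Theta(g^-)$ and $\Theta(g^+)$ lie in different classes of some point of $\Omega$;*

*(b) $\bigcap_{n\ge0}g^n\mathfrak h$ has at most one point.*

*Proof.* Clearly $g$ has infinite order. We may conjugate, and we may replace $(g,\mathfrak h)$ by $(g^{-1},\mathfrak h^*)$. So it suffices to assume $g\mathfrak a\subsetneq\mathfrak a$ and to prove (a) together with
$$\bigcap_{n\ge0}g^n\mathfrak a\subset\{g^+\},\qquad\bigcap_{n\ge0}g^{-n}\mathfrak a^*\subset\{g^-\}. \tag{5.2}$$

Put $c_n=g^nc$ and $\Theta=\Theta(c)$. If $c_1\notin A$, Lemma 4.2 would give $A\subset gA$. So $c_1\in\mathfrak a$, and hence $c_n\in A$ for all $n\ge1$.

By Lemma 5.1(a), translated by $g^{-1}$, the set $g^{-1}\mathfrak a^*$ lies in a single class $A'$ of $c$. This class contains $c_n$ for all $n\le-1$. Since $c_{-1}\in\mathfrak a^*$, we have $A'\ne A$. By (L1) and equivariance, every path from $c_i$ to $c_k$ passes through $c_j$ whenever $i<j<k$.

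Suppose $g$ fixed a point of $\Theta$. Then all the $c_n$ would lie at the same finite Tits distance from that point. But the preceding observation gives $d_T(c_0,c_n)=n\,d_T(c_0,c_1)$, which is unbounded. Hence $g^\pm\notin\Theta$.

Each of the sets $\Theta(g^\pm)$ is therefore connected and disjoint from $\Theta$. By (4.1), any class of $c$ whose closure meets one of these sets contains it. Applying Lemma 2.1(a) to $c$, we get
$$\Theta(g^+)\subset A,\qquad\Theta(g^-)\subset A'.$$
This proves (a).

If $w\ne g^+$ lies in every $g^n\mathfrak a$, then the points $g^{-n}w\in A$ accumulate in $\Theta(g^-)$. This forces $\Theta(g^-)\subset A$, a contradiction. Likewise, if $w\ne g^-$ lies in every $g^{-n}\mathfrak a^*$, then the points $g^nw\in g^{-1}\mathfrak a^*\subset A'$ accumulate in $\Theta(g^+)$, again a contradiction. This proves (5.2). ∎

An action on an $\mathbb R$-tree by homeomorphisms is *non-nesting* if no element maps an arc properly into itself. Arcs are compact and nondegenerate, and arc stabilizers are pointwise stabilizers.

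**Proposition 5.3.** *$G$ has a non-nesting action by homeomorphisms on an $\mathbb R$-tree $T$, with finite arc stabilizers and no global fixed point. If $g\in G$ fixes no point of $T$, then $g\mathfrak h\subsetneq\mathfrak h$ for some $\mathfrak h\in\mathcal H$.*

*Proof.* **Construction.** Let $\widehat T$ be the set of functions $x:\mathcal H\to[0,1]$ such that $x(\mathfrak h)+x(\mathfrak h^*)=1$ for all $\mathfrak h$, and
$$\mathfrak h\subsetneq\mathfrak k\ \Longrightarrow\ x(\mathfrak h)=0\ \text{ or }\ x(\mathfrak k)=1. \tag{5.3}$$
Give $\widehat T$ the product topology. Then $G$ acts on it by homeomorphisms.

For a finite subfamily of $\mathcal H$ closed under complements, the same conditions describe the usual finite tree dual to a nested family, with one edge for each pair $\{\mathfrak h,\mathfrak h^*\}$. The space $\widehat T$ is the inverse limit of these trees under edge collapses, so it is a continuum.

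Choose summable weights $w_{\mathfrak h}>0$. The metric $\sum w_{\mathfrak h}|x(\mathfrak h)-y(\mathfrak h)|$ induces the topology of $\widehat T$. It is $0$-hyperbolic, being a limit of tree pseudometrics. A connected $0$-hyperbolic metric space is an $\mathbb R$-tree [Ch], so $\widehat T$ is an $\mathbb R$-tree. Since its arcs are geodesics, every coordinate is monotone along every arc.

Let $T$ be the set of points of $\widehat T$ lying in the interior of some arc. This is a nonempty $G$-invariant subtree.

Say that $[x,y]$ *enters* $\mathfrak h$ if $x(\mathfrak h)<y(\mathfrak h)$. Every arc enters some halfspace. We record three observations.

1. *If $y\in[x,z]$, the arc $[x,y]$ enters $\mathfrak h$, and $[y,z]$ enters $\mathfrak k$, then $\mathfrak k\subset\mathfrak h$.* Monotonicity excludes $\mathfrak k=\mathfrak h^*$. Condition (5.3), applied at $y$, $z$ and $x$ respectively, excludes $\mathfrak h\subsetneq\mathfrak k$, $\mathfrak h\subsetneq\mathfrak k^*$ and $\mathfrak h^*\subsetneq\mathfrak k$. Now use nestedness.

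2. *If $gx\in[x,g^2x]$ and $[x,gx]$ enters $\mathfrak h$, then $g\mathfrak h\subsetneq\mathfrak h$.* The inclusion follows from (1). Equality would give $(gx)(\mathfrak h)=x(\mathfrak h)$.

3. *If $g\mathfrak h\subsetneq\mathfrak h$, then no $y\in T$ has $y(g^n\mathfrak h)=1$ for all $n\ge0$.* Suppose $y$ does, and choose $x\in\widehat T$ with $x(\mathfrak h)=0$. Then $[x,y]$ enters every $g^n\mathfrak h$ with $n\geq 0$. Since $y\in T$, this arc extends beyond $y$. By (1), some halfspace lies in $\bigcap_{n\geq 0} g^n\mathfrak h$. This contradicts Lemmas 5.1(d) and 5.2(b).

**Arc stabilizers.** Every arc contains a point $x$ with $0<x(\mathfrak h)<1$ for some $\mathfrak h$. By nestedness and (5.3), all coordinates of $x$ other than those at $\mathfrak h$ and $\mathfrak h^*$ are $0$ or $1$. So the stabilizer of $x$ preserves $\{\mathfrak h,\mathfrak h^*\}$, and it is finite by Lemma 5.1(c).

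**No global fixed point.** Take $g$ with $g\mathfrak a\subsetneq\mathfrak a$. If $g$ fixes $y\in T$, then $y(g^n\mathfrak a)$ is independent of $n\in\mathbb Z$. By (5.3) its value is $1$ or $0$. This contradicts (3), applied to $(g,\mathfrak a)$ or to $(g^{-1},\mathfrak a^*)$.

**Non-nesting.** Suppose $g[x,y]\subsetneq[x,y]\subset T$. Replacing $g$ by $g^2$, we may assume that $g$ preserves the orientation of the arc. Exchanging $x$ and $y$ if necessary, we may assume $gx\ne x$. Then $x,gx,g^2x,\dots$ is strictly increasing along $[x,y]$.

Let $[x,gx]$ enter $\mathfrak h$. By (2), $g\mathfrak h\subsetneq\mathfrak h$. By monotonicity $y(g^{n+1}\mathfrak h)>0$, so $y(g^n\mathfrak h)=1$ for all $n\ge0$. This contradicts (3).

**Elements without fixed points.** Suppose $g$ fixes no point of $T$. Pick $u\in T$, and let $P$ be the projection onto $[u,gu]$. The map $P\circ g$ has a fixed point $v$ in $[u,gu]$. Then $v\in[u,gv]$ and $v\in[gu,gv]$. The second relation gives $g^{-1}v\in[u,v]$, and therefore $v\in[g^{-1}v,gv]$. Apply (2) with $x=g^{-1}v$. ∎

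**Proposition 5.4.** *If $G$ splits nontrivially over a two-ended subgroup $C$, then every element $g\in C$ of infinite order fixes a point of $T$.*

*Proof.* We first show that $\partial X\setminus\{g^\pm\}$ is the disjoint union of two nonempty open $g$-invariant sets.

Let $e$ be an edge of the Bass–Serre tree with stabilizer $C$, and let $v$ be a vertex. Partition $G$ as $G_1\sqcup G_2$, assigning $u\in G$ according to the side of $e$ containing $uv$. Choose $D$ so that the open $D$-neighbourhoods $U_i$ of the sets $G_io$ cover $X$.

If $u_i\in G_i$ and $d(u_1o,u_2o)<2D$, then $u_1^{-1}e$ lies on one of finitely many segments $[v,sv]$. So $u_1$ lies in one of finitely many right cosets of $C$. Hence $U_1\cap U_2$ lies in a closed metric neighbourhood $N$ of an axis $\gamma$ of $g$. The open $g$-invariant sets $X_i=U_i\setminus N$ partition $X\setminus N$. Each side of $e$ contains points of $Gv$ arbitrarily far from $e$, so each $X_i$ contains points arbitrarily far from $\gamma$.

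Along a ray with endpoint other than $g^\pm$, the convex function $d(\cdot,\gamma)$ tends to infinity. Let $Z_i\subset\partial X\setminus\{g^\pm\}$ be the set of endpoints of rays that eventually lie in $X_i$. The sets $Z_1,Z_2$ partition $\partial X\setminus\{g^\pm\}$. They are $g$-invariant, and they are open by convexity of $d(\cdot,\gamma)$.

To see that $Z_i\ne\emptyset$, take $x_n\in X_i$ with $d(x_n,\gamma)\to\infty$. Translate them by powers of $g$ so that their projections to $\gamma$ stay bounded. The segments from these projections to $x_n$ subconverge to a ray with endpoint in $Z_i$.

Now suppose $g$ fixes no point of $T$. By Proposition 5.3 and Lemma 5.2(a), the sets $\Theta(g^\pm)$ lie in different classes of some point $c'$. In particular $c'\ne g^\pm$, and we may assume $c'\in Z_2$.

Pick $z\in Z_1$, and let $K$ be its component in the compact set $Z_1\cup\{g^\pm\}$. By boundary bumping, $K$ contains $g^+$ or $g^-$. Hence $gK=K$. By Lemma 2.1(a), $K$ meets both $\Theta(g^+)$ and $\Theta(g^-)$. But $K$ is a continuum missing $c'$, so it lies in a single class of $c'$. This is a contradiction. ∎

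## 6. Proofs of the main results

We use three published theorems.

**Levitt's theorem** ([Le, Theorem 1]; see also [DH, Proposition 9.2]). *Let a finitely presented group have a non-nesting action by homeomorphisms on an $\mathbb R$-tree $T$, with no global fixed point. Then it acts isometrically on an $\mathbb R$-tree $T_0$, with no global fixed point, so that every subgroup fixing an arc of $T_0$ fixes an arc of $T$. Given finitely many finitely generated subgroups, each fixing a point of $T$, one may require that each fixes a point of $T_0$.*

**The Rips machine** ([BF2]; we use a special case of [Gu, Main Theorem]). *Let a finitely generated group act minimally, nontrivially and isometrically on an $\mathbb R$-tree, with finite arc stabilizers of bounded order. Then either the group splits over a finite subgroup, or the tree decomposes as a graph of actions in which each vertex action $G_v\curvearrowright Y_v$ is of one of the following types:*

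- *simplicial;*
- *axial: $Y_v$ is a line, and $G_v$ acts through a finitely generated group with dense orbits;*
- *Seifert type: modulo its kernel, the action is dual to an arational measured foliation on a compact $2$-orbifold.*

Here a *graph of actions* is obtained by equivariantly gluing the trees $Y_v$ at points, in the pattern of a simplicial tree called the skeleton.

**Bestvina–Feighn accessibility** [BF1]. *For a finitely presented group, there is a bound on the number of edges in a reduced graph of groups decomposition with two-ended edge groups.* Here *reduced* means that the action on the Bass–Serre tree is minimal, and that at each vertex of valence two with distinct incident edges, the vertex group properly contains both edge groups.

We need the following standard consequence of the Rips machine. Recall that $G$ is one-ended and, by Proposition 3.3, not virtually abelian.

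**Lemma 6.1.** *Suppose $G$ acts isometrically on an $\mathbb R$-tree $T_0$, with finite arc stabilizers and no global fixed point. Then $G$ has a nontrivial minimal action on a simplicial tree $S'$ such that:*

*(a) the edge stabilizers of $S'$ are two-ended and fix no point of $T_0$;*

*(b) every subgroup fixing a point of $T_0$ fixes a vertex of $S'$.*

*Proof.* Pass to the minimal subtree. Since $G$ is one-ended and its finite subgroups have bounded order, $T_0$ is a graph of actions as above. Choose a nondegenerate vertex tree $Y_v$. The kernel of $G_v\curvearrowright Y_v$ is finite.

If $Y_v$ were simplicial, collapsing the vertex trees outside its orbit would give a nontrivial splitting of $G$ over a finite group.

If $Y_v$ were axial, then $G_v$ would be infinite and virtually abelian, with finite point stabilizers in $Y_v$. The edges of the skeleton at $v$ would have finite stabilizers. One-endedness would then force $G=G_v$, which is excluded.

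So $Y_v$ is of Seifert type. Its orbifold carries an arational foliation, so it contains an essential two-sided simple closed curve or, if there are mirrors, an essential simple closed $1$-suborbifold. Let $S_v$ be the dual $G_v$-tree. Its edge stabilizers are two-ended, and by arationality they fix no point of $Y_v$. Hence they fix no point of $T_0$. The stabilizers of points of $Y_v$ are finite or peripheral, so they fix vertices of $S_v$.

There is therefore a $G_v$-equivariant map, not necessarily continuous, from $Y_v$ to the vertex set of $S_v$. Replace the translates of $Y_v$ by translates of $S_v$, using this map on the gluing points, and replace all other vertex trees by points. The result is a simplicial $G$-tree that receives an equivariant map from $T_0$. Let $S'$ be its minimal subtree. ∎

**Proof of Theorem B.** We have assumed that the theorem fails, and have constructed the tree $T$ of §5.

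Consider minimal simplicial $G$-trees without inversions such that all edge stabilizers are two-ended, and edges in different orbits have non-commensurable stabilizers. We allow the one-point tree. Every such tree is reduced: if a vertex group equalled one incident edge group, that edge group would be commensurable with the other incident edge groups. By accessibility, there is such a tree $S$ with the largest possible number of orbits of edges.

For each orbit of edges of $S$, choose an element of infinite order in a corresponding edge stabilizer. By Proposition 5.4, each of these finitely many elements fixes a point of $T$. Levitt's theorem gives an isometric action on an $\mathbb R$-tree $T_0$, with finite arc stabilizers and no global fixed point, in which each of them fixes a point. Every edge stabilizer of $S$ then has a finite orbit in $T_0$, and so fixes a point of $T_0$.

Let $S'$ be given by Lemma 6.1. By (b), the edge stabilizers of $S$ fix vertices of $S'$. By (a), none of them is commensurable with an edge stabilizer of $S'$.

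Form the standard refinement [GL, Proposition 2.2]. That is, equivariantly replace each vertex of $S$ by a copy of $S'$, and attach each edge of $S$ at vertices fixed by its stabilizer. Let $\widehat S$ be the minimal subtree of the result. It collapses onto $S$, so it contains all the edges of $S$.

The tree $\widehat S$ also contains a new edge. Otherwise there would be an equivariant map $S\to S'$, which is onto by minimality. Some edge stabilizer of $S$ would then lie in an edge stabilizer of $S'$, and the two would be commensurable.

The stabilizer of a new edge lies in an edge stabilizer of $S'$. It is infinite because $G$ is one-ended. So it is two-ended, and it is not commensurable with any edge stabilizer of $S$. Collapse all new edges of $\widehat S$ except those in one orbit. This gives a tree of the kind considered above with more orbits of edges than $S$. The contradiction proves Theorem B. ∎

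**Proof of Theorem A.** For one-ended groups, Theorem B gives the Mittag-Leffler condition, and hence semistability of $X$ and of $G$ [GS, §§1 and 4].

In general, by Dunwoody's accessibility theorem [Du], $G$ is the fundamental group of a finite graph of groups with finite edge groups and with vertex groups that are finite or one-ended. The vertex groups of a splitting of a CAT(0) group over finite groups are CAT(0), by the Convex Splitting Theorem of Hruska and Ruane [HR]. So the vertex groups are semistable. By Mihalik [M1], the fundamental group of a finite graph of finitely presented semistable groups with finite edge groups is semistable. ∎

**Proof of Corollary C.** (1) For a finitely presented semistable group, $H^2(G;\mathbb ZG)$ is free abelian [GM].

(2) Semistability of $X$ is equivalent to pointed $1$-movability of $\partial X$ [GS, Proposition 2.1]. A metrizable continuum is pointed $1$-movable if and only if it has the shape of a locally connected continuum [Kr].

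(3) Choose $R\ge\lambda r$ so that every loop outside $B(p,R)$ is null-homotopic outside $B(p,r)$, and apply Theorem B. ∎
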